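\documentclass[11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\bK}{\mathbf K}
\newcommand{\bP}{\mathbf P}
\newcommand{\cc}{\mathfrak c}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lrd}{\operatorname{lrd}}

\title{Rational periodic points of regular polynomial automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

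\begin{document}
\maketitle

\begin{abstract}
We deduce from Vojta's height inequality the uniform boundedness of rational periodic points for H\'enon maps and, in every dimension, for regular polynomial automorphisms. We also deduce a lower bound of Lang's type for the canonical height. A proof of Vojta's inequality has recently been announced. It is the only input of this paper which is not in the refereed literature.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the number of rational periodic points of a polynomial automorphism of affine space. We begin by describing the maps under consideration and the Diophantine inequality on which our results rest.

\paragraph{Regular automorphisms.} Let $f$ be a polynomial automorphism of $\A^n$ of degree at least two. Then $f$ and $f^{-1}$ extend to birational maps of $\PP^n$, and $f$ is called regular if their indeterminacy loci are disjoint. This notion is due to Sibony \cite{Sib}. The basic examples are the H\'enon maps
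$$(x,y)\mapsto(y,\,p(y)-\gamma x),\qquad \deg p\geq2,\quad\gamma\neq0,$$
and their compositions. By Friedland--Milnor \cite{FM}, every automorphism of $\A^2$ whose dynamical degree $\lim_j(\deg f^j)^{1/j}$ exceeds one is conjugate to such a composition.

A regular automorphism over a number field $K$ has only finitely many periodic points in $K^n$. This was shown in increasing generality by Silverman \cite{Sil94}, Denis \cite{Den} and Marcello \cite{Mar}. In analogy with the conjecture of Morton--Silverman \cite{MS} for endomorphisms of $\PP^n$, one expects a bound depending only on $n$, $\deg f$ and $[K:\Q]$; see \cite{Ing,list} for the case of H\'enon maps. Since $f$ does not extend to an endomorphism of $\PP^n$, this problem is not a case of the Morton--Silverman conjecture.

\paragraph{Vojta's inequality.} We denote by (V) the inequality of Vojta \cite{Voj} which bounds the canonical height function $h_{K_X}$ of algebraic points of bounded degree on a smooth projective variety $X$. It is stated precisely in Section~\ref{sec:statement}. A proof of a stronger inequality is given in a December 2026 preprint of OpenAI \cite[Thm A]{OAI}; see \cite[\S1]{Mel} for a related announcement of Alp\"oge. We have not checked this proof, and we keep (V) as a visible hypothesis. If \cite{OAI} is correct, then all results below are unconditional. Otherwise they are consequences of Vojta's conjecture.

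\subsection{Results}

Our first result solves the uniform boundedness problem in every dimension.

\medskip
\noindent{\bf Theorem A.}
\emph{Assume \textup{(V)}. For all $n,d,r$ there is a number $B(n,d,r)$ such that each regular automorphism of $\A^n$ of degree $d$ over a number field $K$ with $[K:\Q]\leq r$ has at most $B(n,d,r)$ periodic points in $K^n$.}
\medskip

In dimension two, this covers all automorphisms of positive entropy.

\medskip
\noindent{\bf Corollary.}
\emph{Assume \textup{(V)}. Let $f$ be an automorphism of $\A^2$ over a number field $K$ with dynamical degree $\lambda>1$. Then the number of periodic points of $f$ in $K^2$ is bounded in terms of $\lambda$ and $[K:\Q]$.}
\medskip

Our second result concerns the canonical height $\hat h_f$ studied by Kawaguchi \cite{Kaw} and Lee \cite{Lee}. Let $h(f)$ be the height of the coefficients of $f$, and let $h_K(f)$ be the least height of a conjugate of $f$ by an affine map over $K$.

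\medskip
\noindent{\bf Theorem B.}
\emph{Assume \textup{(V)}. There is $\kappa=\kappa(n,d,r)>0$ such that, for $f$ and $K$ as in Theorem~A, every $P\in K^n$ with Zariski dense orbit satisfies}
$$\hat h_f(P)\geq\kappa\max(1,h_K(f)).$$
\emph{If $n=2$, then this inequality holds for every $P\in K^2$ which is not periodic.}

\paragraph{Earlier work.} The closest result known to us is due to Ingram \cite{Ing}. For the family $(x,y)\mapsto(y,x+y^2+c)$ he obtained bounds as in Theorems A and B, with constants depending on the number of places at which $c$ is not integral. He also conjectured a list of the possible periods over $\Q$. For maps with integer coefficients, cycles of integral points have bounded length; see Pezda \cite{Pez}. Kim--Krieger--Postolache--Szeto \cite{KKPS} showed that $B(2,d,1)$ has to grow at least quadratically along odd $d$. Gauthier--Vigny \cite{GV} proved a Northcott property for a fixed regular automorphism of the plane over a function field. We do not know of a previous bound over a number field which is independent of the bad places, conditional or not, even for quadratic H\'enon maps.

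More is known in dimension one. Looper \cite{Loo} deduced the analogues of Theorems A and B for polynomials from a case of Vojta's conjectures, and Zhang \cite{Zha} recently obtained unconditional bounds for unicritical polynomials of degree at least four. Looper's argument uses equidistribution at the bad places. Ours requires no description of the local dynamics. On the other hand it uses ultraproducts, and it does not produce values for $B$ and $\kappa$.

\subsection{Idea of proofs}

Suppose that Theorem A fails. Then a limit of counterexamples gives a family of regular automorphisms over a base $T$, together with a family of invariant subvarieties $Y$ in which the rational periodic points are dense. We measure all heights in units of the height of the parameter. Our aim is to show that $(Y,f)$ has a birational model of negligible height. This takes three steps.

First, regularity gives integers $a,b,D$ such that $G_t=(f^{at},f^{-bt})$ extends to a morphism $\PP^n\to\PP^{2n}$ of degree $D^t$. If $P$ is periodic, then the height of $G_t(P)$ is bounded independently of $t$. Thus, on a suitable model $X\to T$ of $Y$, the hyperplane class of $Y$ extends to a semi-ample $\Q$-divisor $D^{-t}L$ for which periodic points have height $O(D^{-t})$.

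Second, we apply (V) to high fibre powers of a weakly semistable model $X\to T$. The discriminant term does not grow with the number of factors. Hence most periodic points have height at most $\varepsilon$ for the relative canonical class $\omega_{X/T}$. The use of fibre powers in uniformity problems goes back to Caporaso--Harris--Mazur \cite{CHM} and Abramovich \cite{Abr}, and Ih \cite{Ih} combined it with Vojta's conjecture.

Third, the direct image of the adjoint class $\omega_{X/T}+(\dim Y+2)D^{-t}L$ is weakly positive by a theorem of Viehweg \cite{Vie}. It follows that determinants of adjoint forms, evaluated at periodic points, have almost no zeros in the arithmetic sense. Therefore their cross ratios have small height. These cross ratios determine $(Y,f)$ birationally.

Now there are two possibilities. If the cross ratios determine the parameter up to finitely many choices, then the parameter has small height, which is absurd. Otherwise we can move the parameter without changing $(Y,f)$ birationally, and this lowers the dimension of $T$. A descent of similar kind over function fields was carried out by Chatzidakis--Hrushovski \cite{CH}.

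\subsection{Organization of the paper}

\paragraph{Outline.} Section~\ref{sec:regular} contains what we need about regular automorphisms, and Section~\ref{sec:statement} gives the precise statements. In Section~\ref{sec:ultra} we set up heights on ultraproducts. The geometric input is prepared in Section~\ref{sec:families} and combined with (V) in Section~\ref{sec:cross}. Section~\ref{sec:descent} deals with fields of definition. The theorems are proved in Section~\ref{sec:proofs}.

\paragraph{Conventions and notation.} All fields have characteristic zero and varieties are geometrically integral. Orbits are two-sided. We write $h$ for the absolute logarithmic Weil height on affine or projective space, and we use the height machine as in \cite{BG}. For a number field $k$ we put $\lrd(k)=\log|\operatorname{disc}k|/[k:\Q]$. Line bundles are written additively, and obvious pullbacks are omitted from the notation. If $X\to T$ is a morphism, then $X^\nu$ denotes the $\nu$-fold fibre power over $T$.

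\section{Regular automorphisms}\label{sec:regular}

Let $f$ be a regular automorphism of $\A^n$. Put $d_\pm=\deg f^{\pm1}$, and let $I^\pm$ be the indeterminacy locus of $f^{\pm1}$ in the hyperplane at infinity $H_\infty$.

\paragraph{Degrees.} The following facts are in \cite[\S2.3]{Sib}; see also \cite[\S7.1]{Sil07}. The map $f$ contracts $H_\infty$ to $I^-$. For $j\geq1$, the iterate $f^{\pm j}$ has degree $d_\pm^j$ and indeterminacy locus $I^\pm$. Further, there are positive integers $a,b$ with $a+b=n$ and $d_+^a=d_-^b$. We denote this common value by $D$. It follows that for each $t\geq1$ the map $(f^{at},f^{-bt}):\A^n\to\A^{2n}$ extends to a morphism
\begin{equation}\label{eq:G}
G_t:\PP^n\to\PP^{2n},\qquad G_t^*\mathcal O(1)=\mathcal O(D^t).
\end{equation}

\begin{lemma}\label{lem:curve}
No curve in $\A^n$ is invariant under a nontrivial iterate of $f$.
\end{lemma}
\begin{proof}
If there is one, then there is an irreducible curve $C$ with $f^t(C)=C$ for arbitrarily large $t$. Both components of $G_t$ restrict to automorphisms of $C$. Hence $G_t^*\mathcal O(1)$ has degree at most $2\deg C$ on the closure of $C$. This contradicts \eqref{eq:G}.
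\end{proof}

\paragraph{Canonical heights.} Suppose that $f$ is defined over $\Qb$. For $P\in\Qb^n$ we put
$$\hat h^\pm(P)=\lim_{j\to\infty}d_\pm^{-j}h(f^{\pm j}P),\qquad\hat h_f=\hat h^++\hat h^-.$$
The limits exist because $h\circ f^{\pm1}\leq d_\pm h+O(1)$. The function $\hat h_f$ vanishes at periodic points, it is compatible with affine conjugation, and it satisfies
\begin{equation}\label{eq:shift}
\hat h_f(f^jP)\leq D^{|j|}\hat h_f(P),\qquad j\in\Z.
\end{equation}
The comparison of $h$ with $\hat h_f$ is due to Kawaguchi \cite{Kaw} and Lee \cite{Lee}. We need a version in which the error is linear in $h(f)$, and we include a proof.

\begin{lemma}\label{lem:comparison}
There is $c_0=c_0(n,d_+)$ such that $h(P)\leq2\hat h_f(P)+c_0(1+h(f))$ for all $P\in\Qb^n$.
\end{lemma}
\begin{proof}
Let $k$ be a number field over which $f$ and $P$ are defined, and let $n_v=[k_v:\Q_v]/[k:\Q]$ be the weight of a place $v$. Put $g_1=f^a$, $g_2=f^{-b}$ and $u_v(x)=\log\max(1,|x_1|_v,\dots,|x_n|_v)$.

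The coefficients of $f^{-1}$ are the unique solution of the linear system $f^{-1}\circ f=\mathrm{id}$. By Macaulay's theorem, each monomial $X_i^{(n+1)D}$ lies in the ideal of the forms defining $G_1$, and such a representation is again found by solving a linear system. The sizes of both systems are bounded in terms of $n$ and $d_+$. Thus Cramer's rule gives numbers $b_v\geq0$, almost all zero, with $2\sum n_vb_v\leq c_0(1+h(f))$ and $|u_v(G_1x)-Du_v(x)|\leq b_v$ for all $x\in k^n$. In particular
\begin{align}
u_v(g_ix)+b_v&\leq D\,(u_v(x)+b_v)\qquad(i=1,2),\label{eq:up}\\
\max_iu_v(g_ix)-b_v&\geq D\,(u_v(x)-b_v).\label{eq:down}
\end{align}
By \eqref{eq:up} the sequence $D^{-t}(u_v(g_i^tP)+b_v)$ decreases to a limit $\gamma_{i,v}\geq0$. We have $\hat h_f(P)=\sum n_v(\gamma_{1,v}+\gamma_{2,v})$.

Suppose that $u=u_v(P)$ exceeds $2b_v$. By \eqref{eq:down} there is for each $t$ a word $w$ of length $t$ in $g_1,g_2$ with $u_v(wP)\geq D^tu/2$. The two letters commute and $g_1^bg_2^a=\mathrm{id}$. If both letters occur at least $n$ times, then $w$ equals a word of length $t-n$. In that case \eqref{eq:up} gives $u_v(wP)\leq\frac32D^{t-n}u$, which is impossible since $D^n\geq4$.

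Hence one letter occurs $s<n$ times. If $g_i$ is the other letter, then \eqref{eq:up} gives $u_v(g_i^{t-s}P)+b_v\geq D^{t-s}u/2$. As $t$ is arbitrary, we obtain $\max_i\gamma_{i,v}\geq u/2$. So every place satisfies $u_v(P)\leq2b_v+2(\gamma_{1,v}+\gamma_{2,v})$, and summing over $v$ proves the lemma.
\end{proof}

\section{Statement of main results}\label{sec:statement}

We use the following inequality. It is the case of the empty divisor in \cite[Conj.~2.3]{Voj}.

\medskip
\noindent{\bf Inequality (V).}
\emph{Let $X$ be a smooth projective variety over a number field $k$, let $A$ be an ample divisor on $X$, and let $r\geq1$ and $\varepsilon>0$. Then there is a proper closed subset $Z\subset X$ such that}
$$h_{K_X}(x)\leq\lrd(k(x))+\varepsilon h_A(x)+O(1)$$
\emph{for all $x\in(X\setminus Z)(\Qb)$ with $[k(x):k]\leq r$.}

\begin{theorem}\label{thm:main}
Assume \textup{(V)} and let $n,d\geq2$ and $r\geq1$. There exist $B$ and $\kappa>0$ such that the following holds for each number field $K$ of degree at most $r$ and each regular automorphism $f$ of $\A^n$ over $K$ of degree $d$.
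\begin{itemize}
\item[(i)] At most $B$ points of $K^n$ are periodic under $f$.
\item[(ii)] If $P\in K^n$ has Zariski dense orbit, then $\hat h_f(P)\geq\kappa\max(1,h_K(f))$.
\end{itemize}
\end{theorem}

Part (i) is Theorem A. Part (ii) gives Theorem B, because for $n=2$ every infinite orbit is dense by Lemma~\ref{lem:curve}. The corollary follows from (i) and the normal form in \cite[\S2]{FM}. Indeed the theorem of Jung--van der Kulk holds over $K$, and so an automorphism of $\A^2$ with dynamical degree $\lambda>1$ is conjugate over $K$ to a composition of H\'enon maps. This composition is regular of degree $\lambda$.

\begin{remark}
In (ii) one cannot replace ``dense'' by ``infinite'' in every dimension. For example, take $n=4$ and $f=f_1\times f_2$ with quadratic H\'enon maps $f_1,f_2$. Fix $f_1$ and a non-periodic point $P_1$, let $f_2$ vary among maps with a rational fixed point $P_2$, and consider $P=(P_1,P_2)$.
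\end{remark}

\section{Heights on ultraproducts}\label{sec:ultra}

This section introduces a language for sequences of algebraic points. It is an elementary part of the formalism of globally valued fields \cite{BDHS}.

Fix a nonprincipal ultrafilter on the set of indices $i\geq1$. Limits in $i$, and the words ``almost all $i$'', refer to this ultrafilter. Let $\Omega$ be the ultrapower of $\Qb$. It is an uncountable algebraically closed field containing $\Qb$. The classes of sequences of bounded degree over $\Q$ form an algebraically closed subfield $\Omega_b$. By a \emph{limit field} we mean the ultraproduct $\bK\subset\Omega_b$ of a sequence of number fields $K_i$ whose degrees are bounded by some $r$. Varieties and maps over $\Omega$ are represented by sequences of such objects over $\Qb$. By {\L}o\'s's theorem, a constructible property holds over $\Omega$ if and only if it holds for almost all $i$.

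\paragraph{Heights.} A \emph{scale} is a sequence of real numbers $h_i\geq1$ with $\lim h_i=\infty$. Given a scale, we put $\hgt(\alpha)=\lim h(\alpha_i)/h_i$ for each finite tuple $\alpha$ in $\Omega$. If a polynomial $R$ over $\Qb$ satisfies $R(\alpha,\beta)=0$ and $R(\alpha,\,\cdot\,)\neq0$, then the usual bound for the height of a root gives
\begin{equation}\label{eq:algebraic}
\hgt(\beta)\leq(\deg R)\hgt(\alpha).
\end{equation}
Thus $\Omega_h=\{\alpha\in\Omega_b;\ \hgt(\alpha)<\infty\}$ is an algebraically closed field containing $\Qb$.

Let $X$ be a projective variety over $\Qb$ with a model over a number field $k$. For $x\in X(\Omega_h)$ and a $\Q$-Cartier $\Q$-divisor $L$ on $X$, we define
$$\hgt_L(x)=\lim h_L(x_i)/h_i,\qquad\delta(x)=\lim\lrd(k(x_i))/h_i.$$
The real number $\hgt_L(x)$ is additive and functorial, and it depends only on the $\Q$-linear equivalence class of $L$.

The function $\lrd$ increases with the field and is subadditive on composita. Moreover, an algebraic number $\alpha$ of degree at most $r$ satisfies $\lrd(\Q(\alpha))\leq2rh(\alpha)+\log r$ by Mahler \cite{Mah}. Hence $\delta(x)$ is finite and independent of $k$. A field of degree at most $r$ which is generated by $\alpha_1,\dots,\alpha_\nu$ is already generated by at most $r$ of these elements. Therefore it satisfies
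\begin{equation}\label{eq:disc}
\lrd(\Q(\alpha_1,\dots,\alpha_\nu))\leq2r^2\max_jh(\alpha_j)+r\log r.
\end{equation}
It will be essential that the right hand side does not involve $\nu$.

We call $x\in X(\Omega)$ \emph{generic} if it lies in no proper closed subset of $X$ defined over $\Qb$.

\begin{lemma}\label{lem:generic}
Let $X$ be a normal projective variety over $\Qb$ and let $x\in X(\Omega_h)$ be generic.
\begin{itemize}
\item[(i)] If $L$ is pseudo-effective, then $\hgt_L(x)\geq0$.
\item[(ii)] Let $\varphi\neq0$ be a rational function and let $Z$ be an effective $\Q$-Cartier $\Q$-divisor with $\dv\varphi+Z\geq0$. Then $\hgt(\varphi(x))\leq\hgt_Z(x)$.
\item[(iii)] Assume \textup{(V)}. If $X$ has rational Gorenstein singularities, then $\hgt_{K_X}(x)\leq\delta(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
The height of an effective divisor is bounded below outside its support. Applying this to a multiple of $L+\varepsilon A$, with $A$ ample and $\varepsilon\to0$, proves (i).

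For (ii) we pass to a resolution on which $\varphi$ is a morphism to $\PP^1$. There the pullback of $Z$ is at least $\varphi^*\infty$, and (i) applies.

For (iii) let $\tilde X\to X$ be a resolution. Rational Gorenstein singularities are canonical, so $K_{\tilde X}-K_X$ is effective. The point $x$ lifts to a generic point of $\tilde X$ with the same $\delta$, and this point avoids the exceptional set in (V) for every $\varepsilon$. Thus $\hgt_{K_X}(x)\leq\hgt_{K_{\tilde X}}(x)\leq\delta(x)+\varepsilon\hgt_A(x)$ for all $\varepsilon>0$.
\end{proof}

\paragraph{Independent points.} Let $Y$ be a variety over a countable subfield $F$ of $\Omega$. A family of points of $Y(\Omega)$ is called \emph{independent} if, for every $\nu$, any $\nu$ of its members form a generic point of $Y\times\dots\times Y$ over $F$. For two independent tuples $\bP,\bP'$ of the same length, there is an $F$-isomorphism $F(\bP)\cong F(\bP')$ which sends $\bP$ to $\bP'$.

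\begin{lemma}\label{lem:saturation}
Let $\Gamma\subset Y(\Omega)$ be an ultraproduct of sets $\Gamma_i$. If $\Gamma$ is Zariski dense in $Y$ and $\dim Y\geq1$, then $\Gamma$ contains an infinite independent sequence.
\end{lemma}
\begin{proof}
Suppose that $P_1,\dots,P_\nu$ have been chosen. Only countably many proper closed subsets of $Y$ are defined over $F(P_1,\dots,P_\nu)$, and any finitely many of them miss a point of $\Gamma$. Ultraproducts are countably saturated. Hence there is $P_{\nu+1}\in\Gamma$ outside all of them.
\end{proof}

\section{Adjoint forms in families}\label{sec:families}

Throughout this section we work over $\Qb$. We first recall two known theorems.

\paragraph{Weak semistable reduction.} Let $\pi:X\to T$ be a morphism of projective varieties, with $T$ smooth and with geometrically integral generic fibre. We say that $\pi$ is \emph{mild} if it is flat and if $X\times_TZ$ has rational Gorenstein singularities for every dominant morphism $Z\to T$ from a variety $Z$ with such singularities. Then $\omega=\omega_{X/T}$ is a line bundle whose formation commutes with base change. All fibre powers $X^\nu$ are normal varieties with rational Gorenstein singularities, and
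\begin{equation}\label{eq:canonical}
K_{X^\nu}=K_T+\textstyle\sum_j\pr_j^*\omega.
\end{equation}
Abramovich--Karu \cite[Thm 0.3 and \S6]{AK} proved the following. If $X_0\to T_0$ is a surjective morphism of projective varieties with geometrically integral generic fibre, then there are an alteration $T\to T_0$ and a modification $X$ of the main component of $X_0\times_{T_0}T$ such that $X\to T$ is mild.

\paragraph{Weak positivity.} Let $\pi:X\to T$ be a surjective morphism of smooth projective varieties. Let $M$ be a divisor on $X$ which is $\Q$-linearly equivalent to a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1)$. Then
\begin{equation}\label{eq:viehweg}
\det\pi_*\mathcal O_X(K_{X/T}+M)\quad\text{is pseudo-effective.}
\end{equation}
Indeed this direct image is a direct summand of the direct image of the relative canonical sheaf of a desingularized cyclic cover of $X$. So it is weakly positive by Viehweg \cite[Thm III]{Vie}. See also \cite[Thm 21.1]{HPS}.

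\paragraph{Determinants.} Now let $\pi:X\to T$ be mild with generic fibre $X_\eta$. Let $H$ and $L$ be line bundles on $X$, and let $c,q\geq1$ be integers. Suppose that $L$ is globally generated and that $L\cong qH$ on $X_\eta$. Choose a basis $s_1,\dots,s_m$ of $H^0(X_\eta,\omega+cH)$, where we assume that $m\geq1$. Then
$$\sigma=\det(\pr_j^*s_l)_{1\leq j,l\leq m}$$
is a nonzero rational section of $\sum_j\pr_j^*(\omega+cH)$ on $X^m$. The next lemma controls its poles.

\begin{lemma}\label{lem:det}
There is an effective divisor $\Delta$ on $T$ with the following property. For each $k\geq1$ there exist an alteration $T'\to T$ with $T'$ smooth, a pseudo-effective divisor $\Theta$ on $T'$, and a $\Q$-Cartier $\Q$-divisor $U$ on $X'=X\times_TT'$ such that
\begin{itemize}
\item[(i)] $cH+U\sim_\Q\frac cqL+\frac1k\Delta$ on $X'$, and
\item[(ii)] $Z=\dv\sigma+\sum_j\pr_j^*U-\Theta$ is effective on $X'^m$.
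\end{itemize}
\end{lemma}
\begin{proof}
Write $L\sim qH+V$ with a Cartier divisor $V$ which does not meet $X_\eta$. Choose an effective divisor $\Delta$ on $T$ whose preimage contains the support of $V$. By the covering lemmas \cite[\S4.1.B]{Laz}, there is an alteration $T'\to T$ with $T'$ smooth on which $\Delta=k\Delta'$ for an effective divisor $\Delta'$. Put $U=\frac cqV+\Delta'$. Then (i) holds. Each component of $V$ on $X'$ occurs in the pullback of $\Delta'$ with multiplicity at least one, and therefore
\begin{equation}\label{eq:round}
\lceil\tfrac cqV\rceil\leq U
\end{equation}
as Weil divisors on the normal variety $X'$.

Let $\rho:\tilde X\to X'$ be a resolution on which $\rho^*V$ has simple normal crossing support, and put $M=cH+\lceil\frac cq\rho^*V\rceil$. Then
$$M\sim_\Q\tfrac cqL+\bigl(\lceil\tfrac cq\rho^*V\rceil-\tfrac cq\rho^*V\bigr).$$
We represent $\frac cqL$ by a general member of a large multiple of $L$, divided by the appropriate number. Bertini's theorem then shows that \eqref{eq:viehweg} applies to $M$ and $\tilde X\to T'$.

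Let $E$ be the direct image of $\mathcal O(K_{\tilde X/T'}+M)$ on $T'$. This sheaf is torsion-free. Since $X'$ has rational singularities, $s_1,\dots,s_m$ is a basis of its generic fibre. Let $\Theta$ be the divisor of the rational section $s_1\wedge\dots\wedge s_m$ of $\det E$. It is pseudo-effective by \eqref{eq:viehweg}.

The sheaf $E$ is locally free outside a closed subset of codimension at least two. By flatness, the preimage of this subset in $X'^m$ also has codimension at least two. So it is enough to check (ii) over an open subset of $T'$ on which $E$ has a basis $s_1',\dots,s_m'$. There we have $\dv\sigma-\Theta=\dv\det(\pr_j^*s_l')$. View $s_l'$ as a rational section of $\omega+cH$ on $X'$. Then $\dv s_l'+\lceil\frac cqV\rceil\geq0$, and hence $\dv s_l'+U\geq0$ by \eqref{eq:round}. Thus the divisor of each term in the expansion of the determinant is at least $-\sum_j\pr_j^*U$. The same then holds for their sum, which proves (ii).
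\end{proof}

\section{Cross ratios of points with bounded orbit}\label{sec:cross}

We fix a scale and a subfield $F\subset\Omega_h$ which is finitely generated over $\Qb$. Let $f$ be a regular automorphism of $\A^n$ over $F$, and let $Y\subseteq\A^n$ be a closed subvariety over $F$ of dimension $e\geq1$.

\paragraph{The adjoint map.} Let $\bar Y\subseteq\PP^n$ be the closure of $Y$, let $\tilde Y\to\bar Y$ be a resolution, and let $H$ be the hyperplane class. We put
$$c=e+2,\qquad W=H^0(\tilde Y,K_{\tilde Y}+cH),\qquad m=\dim W.$$
The space $W$ does not depend on the resolution. A basis $s_1,\dots,s_m$ of $W$ defines a rational map $\psi:Y\dashrightarrow\PP^{m-1}$.

This map is birational onto its image. Indeed, by Kawamata--Viehweg vanishing, $h^0(K_{\tilde Y}+jH)$ is given for $j\geq1$ by a polynomial of degree $e$. It is therefore nonzero for some $1\leq j\leq e+1$, and then also for $j=e+1$. So $W$ contains the products of one nonzero section with all linear forms.

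Let $Q_0,\dots,Q_m\in Y(\Omega)$ be independent over $F$. Their images under $\psi$ form a projective frame. Compose $\psi$ with the projective transformation which sends $\psi(Q_1),\dots,\psi(Q_m)$ to the coordinate points and $\psi(Q_0)$ to $(1:\dots:1)$. We call the result the \emph{normalized adjoint map} of $Q_0,\dots,Q_m$. Let $\sigma_j(Q)$ be the determinant of the values of $s_1,\dots,s_m$ at $Q_1,\dots,Q_m$, with $Q_j$ replaced by $Q$. Then the affine coordinates of the image of $Q$ are the cross ratios
\begin{equation}\label{eq:cross}
\varphi_j(Q_0,\dots,Q_m;Q)=\frac{\sigma_j(Q)\,\sigma_1(Q_0)}{\sigma_j(Q_0)\,\sigma_1(Q)},\qquad2\leq j\leq m.
\end{equation}

\paragraph{The key estimate.} We say that a subset $\Gamma\subset Y(\Omega)$ is \emph{bounded} if there are a limit field $\bK$ and a real number $C$ such that
$$\Gamma\subset\bK^n\qquad\text{and}\qquad\hgt(f^jP)\leq C\quad\text{for all }P\in\Gamma,\ j\in\Z.$$

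\begin{proposition}\label{prop:key}
Assume \textup{(V)}. Let $\Gamma$ be bounded and let $\varepsilon>0$. There is a subset $\Gamma_\varepsilon\subseteq\Gamma$, containing no infinite independent sequence, such that all independent points $Q_0,\dots,Q_m,Q$ of $\Gamma\setminus\Gamma_\varepsilon$ satisfy
$$\hgt\bigl(\varphi_j(Q_0,\dots,Q_m;Q)\bigr)\leq\varepsilon,\qquad2\leq j\leq m.$$
\end{proposition}
\begin{proof}
Let $r$ be a bound for the degrees of the fields defining $\bK$. Choose $t$ so large that $q=D^t$ satisfies
\begin{equation}\label{eq:q}
2m(1+2cC)/q\leq\varepsilon.
\end{equation}

1. We first construct a model. Let $T_0$ be a projective variety over $\Qb$ with function field $F$. Let $X_0\subset T_0\times\PP^n\times\PP^{2n}$ be the closure of the graph of $G_t|_{\bar Y}$. Weak semistable reduction gives a mild morphism $X\to T$. Let $H$ and $L$ be the pullbacks to $X$ of the hyperplane bundles of $\PP^n$ and $\PP^{2n}$. Then $L$ is globally generated, and $L\cong qH$ on $X_\eta$ by \eqref{eq:G}. Since $X_\eta$ has rational singularities, $H^0(X_\eta,\omega+cH)$ is obtained from $W$ by extension of scalars. So we are in the situation of Lemma~\ref{lem:det}.

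The inclusion $F\subset\Omega_h$ is a generic point of $T_0$. As $\Omega_h$ is algebraically closed, we can lift it to a generic point $\tau\in T(\Omega_h)$. Each $Q\in\Gamma$ which is generic in $Y$ over $F$ then has a unique lift to $X(\Omega_h)$ above $\tau$, and we denote this lift again by $Q$. It satisfies
\begin{equation}\label{eq:L}
\hgt_L(Q)=\hgt(f^{at}Q,f^{-bt}Q)\leq2C.
\end{equation}

2. Next we apply Vojta's inequality. Let $Q_1,\dots,Q_\nu\in\Gamma$ be independent. They define a generic point $z\in X^\nu(\Omega_h)$. For almost all $i$, the residue field of $z_i$ is generated over a fixed number field by $\tau_i$ and by the coordinates in $\A^n$ of the points $Q_{j,i}$. These coordinates all lie in $K_i$. Thus \eqref{eq:disc} gives $\delta(z)\leq\delta(\tau)+2r^2C$. Now Lemma~\ref{lem:generic}~(iii) and \eqref{eq:canonical} imply
$$\sum_{j=1}^\nu\hgt_\omega(Q_j)\leq\delta(\tau)+2r^2C-\hgt_{K_T}(\tau).$$
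The right hand side is independent of $\nu$ and of the points. We define $\Gamma_\varepsilon$ as the set of those $Q\in\Gamma$ which are generic in $Y$ and satisfy $\hgt_\omega(Q)>1/q$. By the displayed inequality, $\Gamma_\varepsilon$ contains no infinite independent sequence.

3. Finally we use positivity. Let $Q_0,\dots,Q_m,Q\in\Gamma\setminus\Gamma_\varepsilon$ be independent. Take $k\geq1$, apply Lemma~\ref{lem:det}, and lift $\tau$ to a generic point $\tau'\in T'(\Omega_h)$. Our $m+2$ points then define a generic point $z$ of the normal variety $X'^{m+2}$. For any choice $J$ of $m$ of the factors, let $Z_J$ be the pullback of $Z$ under the corresponding projection to $X'^m$. This is an effective $\Q$-Cartier $\Q$-divisor, and
$$Z_J\sim_\Q\sum_{j\in J}\pr_j^*\bigl(\omega+\tfrac cqL\bigr)+\tfrac mk\Delta-\Theta.$$
We have $\hgt_\Theta(\tau')\geq0$ by Lemma~\ref{lem:generic}~(i). Together with \eqref{eq:L} and the definition of $\Gamma_\varepsilon$, this gives
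\begin{equation}\label{eq:Z}
\hgt_{Z_J}(z)\leq m(1+2cC)/q+m\hgt_\Delta(\tau)/k.
\end{equation}
Each of the $m+2$ points occurs equally often in the numerator and in the denominator of \eqref{eq:cross}. Hence the terms involving $U$ and $\Theta$ cancel, and we obtain
$$\dv\varphi_j=Z_{J_1}+Z_{J_2}-Z_{J_3}-Z_{J_4}$$
for suitable $J_1,\dots,J_4$. By Lemma~\ref{lem:generic}~(ii), the height of $\varphi_j(z)$ is at most twice the right hand side of \eqref{eq:Z}. Neither the element $\varphi_j(z)\in\Omega_h$ nor the number $\hgt_\Delta(\tau)$ depends on $k$. So we may let $k\to\infty$, and then \eqref{eq:q} proves the proposition.
\end{proof}

\section{Fields of definition}\label{sec:descent}

We keep the setting of Section~\ref{sec:cross}, and we suppose in addition that $f(Y)=Y$. Here we show that cross ratios determine the pair $(Y,f)$ up to birational conjugation.

Let $\ell>m$ and let $\bP=(P_0,\dots,P_\ell)$ be an independent tuple in $Y(\Omega)$. Denote by $\psi_\bP$ the normalized adjoint map of $P_0,\dots,P_m$. Let
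$$\Lambda_\bP\subset\PP^{m-1}\times\PP^{m-1}$$
be the closure of the image of $(\psi_\bP,\psi_\bP\circ f)$. This is the graph of a birational conjugate of $f|_Y$. Further, let $\cc(\bP)$ be the tuple formed by the cross ratios
$$\varphi_j(P_0,\dots,P_m;P_l)\quad\text{and}\quad\varphi_j(P_0,\dots,P_m;fP_l),\qquad2\leq j\leq m<l\leq\ell.$$

\begin{lemma}\label{lem:graph}
There is $\ell$ such that $\Lambda_\bP$ is defined over $\Q(\cc(\bP))$ for each independent tuple $\bP=(P_0,\dots,P_\ell)$.
\end{lemma}
\begin{proof}
Take an infinite independent sequence $P_0,P_1,\dots$ in $Y(\Omega)$, and let $\psi'$ and $\Lambda$ be the map and the graph attached to $P_0,\dots,P_m$. All but finitely many $P_l$ remain generic over any given finitely generated extension of $F$. Hence the points $(\psi'P_l,\psi'fP_l)$ with $l>m$ are Zariski dense in $\Lambda$.

In the Segre embedding, $\Lambda$ is cut out by the forms of some fixed degree which vanish on it. These forms are the solutions of the linear conditions imposed by our points, and finitely many points suffice, say those with $l\leq\ell$. The conditions then have coefficients in $\Q(\cc(P_0,\dots,P_\ell))$. This proves the claim for one independent tuple. It follows for all of them, since they are conjugate over $F$.
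\end{proof}

From now on $\ell$ is as in Lemma~\ref{lem:graph}.

\begin{corollary}\label{cor:small}
Assume \textup{(V)}. Let $\Gamma\subset Y(\Omega)$ be bounded, and suppose that it contains an infinite independent sequence. Then for each $\varepsilon>0$ there is an independent tuple $\bP\in\Gamma^{\ell+1}$ with $\hgt(\cc(\bP))\leq\varepsilon$.
\end{corollary}
\begin{proof}
The set $\Gamma\cup f(\Gamma)$ is bounded. We apply Proposition~\ref{prop:key} to it, with $\varepsilon/(2m\ell)$ in place of $\varepsilon$. If $(P_l)$ is an infinite independent sequence in $\Gamma$, then $(fP_l)$ is independent as well. After deleting finitely many terms, no $P_l$ and no $fP_l$ lies in the exceptional set. For $l>m$, both $(P_0,\dots,P_m,P_l)$ and $(P_0,\dots,P_m,fP_l)$ are independent. Since $\cc(\bP)$ has at most $2m\ell$ entries, the tuple $\bP=(P_0,\dots,P_\ell)$ has the required property.
\end{proof}

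Let $s$ be a tuple consisting of the coefficients of $f$, of $f^{-1}$ and of generators of the ideal of $Y$. The following lemma treats the case in which $\cc(\bP)$ loses information about $s$.

\begin{lemma}\label{lem:specialize}
Let $\bP$ be an independent tuple in $Y(\Omega_b)$, and suppose that $s$ is not algebraic over $\Qb(\cc(\bP))$. Then there exist over $\Omega_b$ a regular automorphism $f'$ of $\A^n$, a closed subvariety $Y'$ with $f'(Y')=Y'$, and a birational map $\chi:Y\dashrightarrow Y'$ such that
\begin{itemize}
\item[(i)] $\chi\circ f=f'\circ\chi$, and
\item[(ii)] $f'$ and $Y'$ are defined over a field whose transcendence degree over $\Qb$ is smaller than that of $\Qb(s)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $F_1\subset\Omega_b$ be the algebraic closure of $\Qb(\cc(\bP))$. By Lemma~\ref{lem:graph}, the variety $\Lambda_\bP$ is the graph of a birational self-map $f_1$ of a variety $Y_1$, both defined over $F_1$. The map $\psi_\bP$ is a birational conjugation from $(Y,f)$ to $(Y_1,f_1)$.

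Let $S$ be the locus over $F_1$ of the tuple formed by $s$ and by the coefficients of $\psi_\bP$ and $\psi_\bP^{-1}$. We spread out over $S$. After shrinking $S$, each point of $S(F_1)$ gives a regular automorphism $f'$, an invariant subvariety $Y'$ and a birational conjugation from $(Y',f')$ to $(Y_1,f_1)$. Composing its inverse with $\psi_\bP$, we obtain a map $\chi$ satisfying (i).

By assumption, some entry $s_j$ of $s$ is a nonconstant function on $S$. It takes all but finitely many values of $F_1$. So we can choose the point of $S(F_1)$ such that the specialization $s'$ of $s$ has $s_j'\in\Qb$. Then $s'$ lies on the locus of $s$ over $\Qb$, and it is not generic there because $s_j\notin\Qb$. This proves (ii).
\end{proof}

\section{Proof of main results}\label{sec:proofs}

We assume (V) and we prove the two parts of Theorem~\ref{thm:main}.

\subsection{Proof of Theorem~\ref{thm:main}~(i)}

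Let $f$ be a regular automorphism of $\A^n$ over $\Omega_b$, of arbitrary degree. Let $Y\subseteq\A^n$ be a closed subvariety over $\Omega_b$ of positive dimension with $f(Y)=Y$. We call $(Y,f)$ a \emph{bad pair} if there are number fields $K_i$ of bounded degree such that the ultraproduct $\Gamma$ of the sets
$$\Gamma_i=\{P\in Y_i(\Qb)\cap K_i^n;\ P\text{ is periodic under }f_i\}$$
is Zariski dense in $Y$. Here the periods are allowed to be unbounded.

\begin{proof}[Proof of Theorem~\ref{thm:main}~(i)]
1. Suppose that the statement is false. Then there are $K_i$ and $f_i$ as in the theorem for which the number of periodic points in $K_i^n$ tends to infinity. The $f_i$ define a regular automorphism $f$ over a limit field $\bK$. The periodic points define an infinite subset of $\bK^n$ which is mapped onto itself by $f$. Its Zariski closure has a component $Y$ of positive dimension. This component is defined over $\bK$, since its $\bK$-points are dense, and it is invariant under an iterate of $f$. Iterates of $f$ are regular, and so bad pairs exist.

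Among all bad pairs $(Y,f)$ and all tuples $s$ attached to them as in Section~\ref{sec:descent}, we choose one for which $F=\Qb(s)$ has minimal transcendence degree over $\Qb$. Let $K_i$ and $\Gamma$ be as in the definition of a bad pair.

2. Suppose that $h(s_i)$ has a finite limit. Then Northcott's theorem shows that $f_i$ is the same map for almost all $i$. By Lemma~\ref{lem:comparison} its periodic points have bounded height. Those in the sets $\Gamma_i$ also have bounded degree, and so $\Gamma$ is finite. This contradicts $\dim Y\geq1$.

Therefore $h_i=1+h(s_i)$ is a scale. For this scale we have $F\subset\Omega_h$ and $\hgt(s)=1$. Lemma~\ref{lem:comparison} gives $\hgt(f^jP)\leq c_0$ for all $P\in\Gamma$ and $j\in\Z$, so that $\Gamma$ is bounded. By Lemma~\ref{lem:saturation} it contains an infinite independent sequence. Fix an independent tuple $\bP\in\Gamma^{\ell+1}$.

3. We claim that $s$ is not algebraic over $\Qb(\cc(\bP))$. Otherwise there is for each entry $s_j$ of $s$ a polynomial $R_j$ over $\Qb$ with $R_j(\cc(\bP),s_j)=0$ and $R_j(\cc(\bP),\,\cdot\,)\neq0$. Independent tuples are conjugate over $F$. Hence the same polynomials work for every independent tuple $\bP'$ of length $\ell+1$. Then \eqref{eq:algebraic} gives
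$$1=\hgt(s)\leq\Bigl(\sum_j\deg R_j\Bigr)\hgt(\cc(\bP'))$$
for all such $\bP'$. This contradicts Corollary~\ref{cor:small}, and the claim follows.

4. Now Lemma~\ref{lem:specialize} provides $(Y',f')$ and $\chi$. We show that $(Y',f')$ is a bad pair. After enlarging the fields $K_i$ by extensions of bounded degree, we may assume that $\chi_i$ is defined over $K_i$. Let $Y^\circ\subseteq Y$ be a dense open subset on which $\chi$ is defined.

For almost all $i$, the scheme $Y_i$ is integral, $\chi_i$ is a morphism on $Y_i^\circ$, and $\chi_i\circ f_i=f_i'\circ\chi_i$ as rational maps. For such $i$ and every $N\geq1$, we then have $\chi_i\circ f_i^N=(f_i')^N\circ\chi_i$ as rational maps. This identity therefore holds at each point of $Y_i^\circ\cap f_i^{-N}(Y_i^\circ)$. In particular it holds at each point of $Y_i^\circ$ which is fixed by $f_i^N$. Thus $\chi_i$ sends $\Gamma_i\cap Y_i^\circ$ to periodic points of $f_i'$ in $K_i^n$.

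The set $\chi(\Gamma\cap Y^\circ)$ is dense in $Y'$, because $\chi$ is birational. So $(Y',f')$ is a bad pair. By Lemma~\ref{lem:specialize}~(ii), this contradicts the minimal choice made in the first step.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}~(ii)}

\begin{proof}[Proof of Theorem~\ref{thm:main}~(ii)]
1. Suppose that there are $K_i$, $f_i$ and points $P_i\in K_i^n$ with dense orbit such that
$$\hat h_{f_i}(P_i)/\max(1,h_{K_i}(f_i))\to0.$$
After an affine conjugation over $K_i$, we may assume that $h(f_i)=h_{K_i}(f_i)$.

If $h(f_i)$ has a finite limit, then Lemma~\ref{lem:comparison} and Northcott's theorem show that $(f_i,P_i)$ is the same pair for almost all $i$. This pair satisfies $\hat h_{f_i}(P_i)=0$. By \eqref{eq:shift} and Lemma~\ref{lem:comparison}, the orbit of $P_i$ then has bounded height and is finite, which is absurd. So $h_i=1+h(f_i)$ is a scale. Let $\bK$, $f$ and $P$ be the ultraproducts, and let $F$ be the field generated over $\Qb$ by the coefficients of $f$.

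2. Choose integers $N_i\to\infty$ such that $D^{2N_i}\hat h_{f_i}(P_i)\leq h_i$ for all large $i$. Let $\Gamma$ be the ultraproduct of the sets $\{f_i^jP_i;\ |j|\leq N_i\}$. By \eqref{eq:shift} and Lemma~\ref{lem:comparison}, the set $\Gamma$ is bounded with $C=2+c_0$.

Further, $\Gamma$ contains the orbit of $P$, and the closure of this orbit is invariant under $f$. If it were a proper subset of $\A^n$, then for almost all $i$ the point $P_i$ would lie in a proper closed subset invariant under $f_i$. Hence $\Gamma$ is Zariski dense in $Y=\A^n$. By Lemma~\ref{lem:saturation}, we may apply Corollary~\ref{cor:small} to $\Gamma$.

3. For $Y=\A^n$ we have $K_{\PP^n}+cH=H$, so we can take for $\psi$ the inclusion $\A^n\subset\PP^n$. Let $\bP\in\Gamma^{\ell+1}$ be independent. Then $\psi_\bP$ is a projective transformation over $\Q(\bP)$, and the birational map $\psi_\bP\circ f\circ\psi_\bP^{-1}$ of $\PP^n$ is defined over $\Q(\cc(\bP))$ by Lemma~\ref{lem:graph}.

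This map contracts exactly one irreducible hypersurface, namely $\psi_\bP(H_\infty)$. So this hyperplane is also defined over $\Q(\cc(\bP))$. Choose a projective transformation $\beta$ over $\Q(\cc(\bP))$ which sends it to $H_\infty$. Then $\alpha=\beta\circ\psi_\bP$ is an affine map over $\Q(\bP,\cc(\bP))$. The coefficients of $\alpha\circ f\circ\alpha^{-1}$ lie in $\Q(\cc(\bP))$, and we write them as rational functions of $\cc(\bP)$.

4. Let $\bP'\in\Gamma^{\ell+1}$ be any other independent tuple. The $F$-isomorphism $F(\bP)\cong F(\bP')$ turns $\alpha$ into an affine map $\alpha'$ over $\Q(\bP',\cc(\bP'))\subset\bK$. The coefficients of $\alpha'\circ f\circ\alpha'^{-1}$ are the values of the same rational functions at $\cc(\bP')$. Thus \eqref{eq:algebraic} gives a constant $C'$, independent of $\bP'$, such that
$$\lim h(\alpha_i'\circ f_i\circ\alpha_i'^{-1})/h_i\leq C'\hgt(\cc(\bP')).$$
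The left hand side is at least one, since $f_i$ has minimal height among its affine conjugates over $K_i$. By Corollary~\ref{cor:small}, the right hand side is smaller than one for a suitable $\bP'$. This contradiction completes the proof of Theorem~\ref{thm:main}.
\end{proof}

{\small
\begin{thebibliography}{BDHS24}

\bibitem[Abr97]{Abr} D.~Abramovich, \emph{A high fibered power of a family of varieties of general type dominates a variety of general type}, Invent. Math. \textbf{128} (1997), 481--494.

\bibitem[AK00]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000), 241--273.

\bibitem[BDHS24]{BDHS} I.~Ben Yaacov, P.~Destic, E.~Hrushovski and M.~Szachniewicz, \emph{Globally valued fields: foundations}, preprint (2024).

\bibitem[B$^+$24]{list} P.~Berger et al., \emph{H\'enon maps: a list of open problems}, Arnold Math. J. \textbf{10} (2024).

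\bibitem[BG06]{BG} E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge Univ. Press, 2006.

\bibitem[CHM97]{CHM} L.~Caporaso, J.~Harris and B.~Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem[CH08]{CH} Z.~Chatzidakis and E.~Hrushovski, \emph{Difference fields and descent in algebraic dynamics I}, J. Inst. Math. Jussieu \textbf{7} (2008), 653--686.

\bibitem[Den95]{Den} L.~Denis, \emph{Points p\'eriodiques des automorphismes affines}, J. Reine Angew. Math. \textbf{467} (1995), 157--167.

\bibitem[FM89]{FM} S.~Friedland and J.~Milnor, \emph{Dynamical properties of plane polynomial automorphisms}, Ergodic Theory Dynam. Systems \textbf{9} (1989), 67--99.

\bibitem[GV22]{GV} T.~Gauthier and G.~Vigny, \emph{The geometric dynamical Northcott property for regular polynomial automorphisms of the affine plane}, Bull. Soc. Math. France \textbf{150} (2022).

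\bibitem[HPS18]{HPS} C.~Hacon, M.~Popa and C.~Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u{a}un}, Contemp. Math. \textbf{712} (2018), 143--195.

\bibitem[Ih02]{Ih} S.-I.~Ih, \emph{Height uniformity for algebraic points on curves}, Compositio Math. \textbf{134} (2002), 35--57.

\bibitem[Ing14]{Ing} P.~Ingram, \emph{Canonical heights for H\'enon maps}, Proc. Lond. Math. Soc. \textbf{108} (2014), 780--808.

\bibitem[Kaw13]{Kaw} S.~Kawaguchi, \emph{Local and global canonical height functions for affine space regular automorphisms}, Algebra Number Theory \textbf{7} (2013), 1225--1252.

\bibitem[KKPS24]{KKPS} H.~Kim, H.~Krieger, M.-I.~Postolache and V.~Szeto, \emph{H\'enon maps with many rational periodic points}, preprint (2024).

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[Lee13]{Lee} C.~G.~Lee, \emph{An upper bound for the height for regular affine automorphisms of $\A^n$}, Math. Ann. \textbf{355} (2013), 1--16.

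\bibitem[Loo21]{Loo} N.~Looper, \emph{The uniform boundedness and dynamical Lang conjectures for polynomials}, arXiv:2105.05240 (2021).

\bibitem[Mah64]{Mah} K.~Mahler, \emph{An inequality for the discriminant of a polynomial}, Michigan Math. J. \textbf{11} (1964), 257--262.

\bibitem[Mar00]{Mar} S.~Marcello, \emph{Sur les propri\'et\'es arithm\'etiques des it\'er\'es d'automorphismes r\'eguliers}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 11--16.

\bibitem[Mel26]{Mel} J.~B.~Mello, \emph{On effective integral points in abelian varieties minus several ample divisors}, arXiv:2612.40668.

\bibitem[MS94]{MS} P.~Morton and J.~H.~Silverman, \emph{Rational periodic points of rational functions}, Int. Math. Res. Not. (1994), 97--110.

\bibitem[OAI26]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026.

\bibitem[Pez02]{Pez} T.~Pezda, \emph{On cycles and orbits of polynomial mappings $\Z^2\to\Z^2$}, Acta Math. Inform. Univ. Ostraviensis \textbf{10} (2002), 95--102.

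\bibitem[Sib99]{Sib} N.~Sibony, \emph{Dynamique des applications rationnelles de $\PP^k$}, Panor. Synth\`eses \textbf{8}, Soc. Math. France, 1999, 97--185.

\bibitem[Sil94]{Sil94} J.~H.~Silverman, \emph{Geometric and arithmetic properties of the H\'enon map}, Math. Z. \textbf{215} (1994), 237--250.

\bibitem[Sil07]{Sil07} J.~H.~Silverman, \emph{The arithmetic of dynamical systems}, Graduate Texts in Mathematics 241, Springer, 2007.

\bibitem[Vie83]{Vie} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. \textbf{1} (1983), 329--353.

\bibitem[Voj98]{Voj} P.~Vojta, \emph{A more general abc conjecture}, Int. Math. Res. Not. (1998), 1103--1116.

\bibitem[Zha26]{Zha} R.~Zhang, \emph{Dynamical uniform boundedness for unicritical polynomials}, arXiv:2609.13431 (2026).

\end{thebibliography}
}

\end{document}
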